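# An index theorem and Ext vanishing for $p$-adic spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $p$-adic spherical varieties with reductive stabilizer and their Whittaker inductions, in every residue characteristic. We prove that all homological multiplicities are finite, and we express their alternating sum through the regular germs of the character. For strongly tempered varieties and tempered representations, we prove that the higher Ext groups vanish. This gives a multiplicity formula for all such varieties by one argument. In particular, it settles the multiplicity formula for the $E_7$ model, the last open $p$-adic case among the ten Wan–Zhang models.

## 1. Introduction

### Setting

Let $F/\mathbb Q_p$ be finite, with integers $\mathcal O$, uniformizer $\varpi$, residue cardinality $q$, and an additive character $\psi$ of conductor $\mathcal O$. We use the same letter for an algebraic group and its $F$-points.

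Let $G$ be connected reductive, with a nondegenerate invariant symmetric form on $\mathfrak g$. Fix an even $\mathfrak{sl}_2$-triple, possibly zero. It has a cocharacter $\lambda$, a grading $\mathfrak g=\bigoplus\mathfrak g(i)$, and nilpotent elements $e\in\mathfrak g(2)$, $f\in\mathfrak g(-2)$. Let $M=Z_G(\lambda)$, let $U$ have Lie algebra $\mathfrak u=\bigoplus_{i>0}\mathfrak g(i)$, and put $\xi(\exp Z)=\psi\langle f,Z\rangle$.

Let $H$ be a connected reductive subgroup centralizing the triple, and $\chi$ a character of $H$. **We assume that $R=HU$ is spherical in $G$.** This includes all connected reductive spherical subgroups, the Bessel and Shalika models, and the ten models of [WZ1]. For $\pi$ smooth of finite length, put
$$m(\pi)=\dim\operatorname{Hom}_R(\pi,\chi\xi),\qquad \operatorname{EP}(\pi)=\sum_i(-1)^i\dim\operatorname{Ext}^i_R(\pi,\chi\xi).$$
The model is *strongly tempered* if Harish-Chandra's function $\Xi^M$ is integrable over $H$. In examples one first divides by $Z_G\cap H$.

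For semisimple $t$, let $G_t$ be the connected centralizer and $\mathfrak g^t$ its Lie algebra. Near $0\in\mathfrak g^t$ we have Harish-Chandra's expansion [HC]
$$\Theta_\pi(te^X)=\sum_Oc_{\pi,O}(t)\,\hat\mu_O(X).$$
Here $O$ runs over the nilpotent orbits of $\mathfrak g^t$, $\mu_O$ is the self-dual Liouville measure, and $\hat\mu_O(X)=\int\psi\langle X,Y\rangle\,d\mu_O(Y)$. Put $D^R(t)=|\det(1-t\mid\mathfrak r/\mathfrak r^t)|$, and define $D^H$ and $D^U$ similarly.

For $L=G_t$ with $t\in H$ semisimple, put
$$T_L=(Z_L\cap H)^\circ,\qquad L^\natural=\{t\in H\text{ semisimple}:G_t=L\},\qquad w_L=[N_H(L):(H\cap L)^\circ].$$
Following [Wan], call $L$ *relevant* if it is quasi-split, $T_L$ is anisotropic, and $\dim(R\cap L)-\dim T_L$ is the dimension of the flag variety of $L$. There are finitely many such $L$ up to $H$-conjugacy. The set $L^\natural$ is open in $Z_L\cap H$, whose Haar measure we normalize by $\operatorname{vol}(T_L)=1$.

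### Results

**Theorem A.** For every $\pi$ of finite length, the spaces $\operatorname{Ext}^i_R(\pi,\chi\xi)$ are finite-dimensional. They vanish when $i$ exceeds the split rank of $H$.

**Theorem B.** Suppose the model is strongly tempered, $\pi$ is irreducible tempered, and $\chi$ is unitary. Then $\operatorname{Ext}^i_R(\pi,\chi\xi)=0$ for $i>0$. Moreover, every element of $\operatorname{Hom}_R(\pi,\chi\xi)$ is an integral of matrix coefficients over $R$, regularized along $U$.

**Theorem C.** There are constants $a_L(O)$, defined in (6.4) and independent of $\pi$ and $\chi$, such that for every $\pi$ of finite length
$$\operatorname{EP}(\pi)=\sum_{L\text{ relevant}/H}\frac1{w_L}\int^*_{L^\natural}\chi(t)^{-1}D^R(t)\sum_{O\text{ regular}}a_L(O)\,c_{\pi,O}(t)\,dt .$$
If $(H\cap L)^\circ=T_L$, then $a_L(O)$ is $1$ when $f\in O$ and $0$ otherwise. Under the hypotheses of Theorem B, the right side equals $m(\pi)$.

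The star denotes an improper integral. List the numbers $|\alpha-1|$, for the eigenvalues $\alpha$ of $t$ on $\mathfrak g$, as $\ell_1(t)\le\dots\le\ell_{\dim G}(t)$. Discard all $t$ with $0<\ell_d(t)\le q^{-2N_d}$ for some $d$, and form the whole sum. Then let $N_1\to\infty$, next $N_2\to\infty$, and so on. For absolutely convergent integrals this is the usual value.

**Theorem D.** Consider Model 10 of [WZ1], so that $G$ is split adjoint $E_7$, $H=\mathrm{PGL}_2$ and $\chi=1$. For irreducible tempered $\pi$,
$$m(\pi)=c_\pi(1)+\frac12\sum_T\int_TD^R(t)\,c_\pi(t)\,dt .$$
Here $T$ runs over the classes of anisotropic maximal tori of $H$, and $c_\pi(t)$ is the coefficient of the unique regular nilpotent orbit of $\mathfrak g^t$. The integrals converge absolutely. For the quaternionic inner form, the same holds without the term $c_\pi(1)$. Both formulas compute $\operatorname{EP}(\pi)$ for every $\pi$ of finite length.

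### Previous work

Ge [Ge] proves $m(\pi)\le1$ for the split Models 6–10. That bound does not say which representations are distinguished. The expected answer is Wan's conjectural multiplicity formula [Wan]. Its Euler–Poincaré form originates with Prasad [Pr], who also predicted Ext vanishing.

- **Finiteness** was known for symmetric varieties [De] and for wavefront varieties of split groups [SV]. Aizenbud and Sayag [AS] showed that finiteness of Hom implies finiteness of Ext. Theorem A needs neither the split nor the wavefront hypothesis.
- **Vanishing** was known for particular models, notably the Gan–Gross–Prasad models [CS, Ch] and triple products [CF]. The Euler–Poincaré formula was deduced there from the known tempered multiplicities.
- **Multiplicity formulas** were proved model by model with Waldspurger's local trace formula [Wa, BP, WZ1]. Its geometric side has been extended to Whittaker inductions of coregular symmetric pairs [BW]. The $E_7$ model was left open in [WZ1, WZ2], and a general proof is posed as a problem in [WZ3].

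Theorem C has the support and the form that Wan predicts. Wan also proposes a recipe for the finitely many constants. We compute ours in the cases stated above, but we do not compare them with that recipe in general. Nor do we treat the epsilon dichotomy or archimedean fields.

### Method

We use no trace formula. We compute Ext by a finite complex on the building of $H$, and sphericity enters through the instability of certain nilpotent covectors.

Several ideas come from earlier work: coefficient systems and alternating sums of idempotents [SS, MS, BKV], bounded contractions of buildings [OS, BS], the compact open subgroups of Rodier and Mœglin–Waldspurger [MW], and Howe's contraction of nilpotent elements, used for symmetric spaces in [RR].

## 2. Idempotents on a building

Let $\mathcal B$ be the extended building of $H$. It is a CAT(0) space with a proper cocompact $H$-action. Distance functions are convex, and projections to closed convex sets are $1$-Lipschitz.

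Fix an invariant triangulation by affine simplices refining the facets. After barycentric subdivision, the vertices of each simplex are invariantly ordered, so the stabilizer $H_\sigma$ fixes $\sigma$ pointwise. Simplices are relatively open. Write $(-1)^\sigma=(-1)^{\dim\sigma}$, and let $C(\mathcal B)$ be the chain complex.

A *consistent system* on a smooth $H$-module $W$ is an equivariant family of idempotents $\varepsilon_x$, $x\in\mathcal B$, constant on simplices, such that:

- (P1) $\varepsilon_\sigma\varepsilon_\tau=\varepsilon_\tau$ if $\sigma$ is a face of $\tau$;
- (P2) $\varepsilon_x$ and $\varepsilon_y$ commute if $d(x,y)\le1$;
- (P3) $\varepsilon_x\varepsilon_z\varepsilon_y=\varepsilon_x\varepsilon_y$ if $z\in[x,y]$.

Put $W_\varepsilon=\sum_x\varepsilon_xW$ and $C(\varepsilon)=\bigoplus_\sigma\sigma\otimes\varepsilon_\sigma W\subset C(\mathcal B)\otimes W_\varepsilon$.

**Proposition 2.1.** There is an equivariant chain retraction $\Psi:C(\mathcal B)\otimes W_\varepsilon\to C(\varepsilon)$. Both complexes are projective resolutions of $W_\varepsilon$.

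*Proof.* For $o,x\in\mathcal B$, define the idempotent
$$\varepsilon^o_x=\varepsilon_x\prod_\tau(1-\varepsilon_\tau),$$
where $\tau$ runs over the simplices with $x\in\bar\tau$ that contain a point closer to $o$ than $x$ is. It vanishes unless $x$ is the point of its simplex nearest to $o$.

(a) *If $\varepsilon_x^o\varepsilon_{x'}^{o'}\ne0$, then $d(x,x')\le d(o,o')$.*

Suppose $x$ is not the projection of $o$ to $[x,x']$. Then points $z\neq x$ of this segment near $x$ are closer to $o$, so $\varepsilon^o_x\varepsilon_z=0$. By (P3), $\varepsilon^o_x\varepsilon_{x'}=0$. The same argument applies at $x'$. Thus $x$ and $x'$ are the projections of $o$ and $o'$ to the segment, which proves (a).

(b) *For $w\in W_\varepsilon$ and every $o$, we have $w=\sum_x\varepsilon^o_xw$, a finite sum.*

If $w\in\varepsilon_yW$, this holds for $o=y$, by (a) and $\varepsilon_y^y=\varepsilon_y$. Move $o$ in steps of length at most $1/4$. By (a), it suffices to prove
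$$\varepsilon^{o'}_{x'}=\sum_{d(x,x')\le1/4}\varepsilon^o_x\varepsilon^{o'}_{x'}\qquad\text{when }d(o,o')\le1/4 .$$
The finitely many idempotents $\varepsilon_y$ with $d(y,x')\le1/2$ commute. On a joint eigenspace, the set $\Sigma$ of these $y$ with $\varepsilon_y=1$ is closed by (P1) and convex by (P3). There $\varepsilon^o_x=1$ exactly when $x$ is the projection of $o$ to $\Sigma$. If $o'$ projects to $x'$, then $o$ projects within $1/4$ of $x'$. This proves (b).

Let $v(x)$ be the first vertex at which $x$ has its largest barycentric coordinate. Choose $\delta>0$ such that $d(x,y)\le\delta$ implies that $v(y)$ is a vertex of the simplex containing $x$. Let $\mathcal B'$ be an iterated barycentric subdivision of mesh at most $\delta/(2+\dim\mathcal B)$, with subdivision map $\mathrm{sd}$. Then $v$ is a simplicial approximation to the identity, so $v_*\mathrm{sd}=1$. Define $\Psi=\Psi'\circ\mathrm{sd}$, where
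$$\Psi'([o_0,\dots,o_k]\otimes w)=\sum_{x_0,\dots,x_k}[v(x_0),\dots,v(x_k)]\otimes\varepsilon^{o_0}_{x_0}\cdots\varepsilon^{o_k}_{x_k}w .$$
By (a), in a nonzero term all $v(x_i)$ are vertices of the simplex containing $x_0$. So the sum lies in $C(\varepsilon)$. By (b), $\Psi$ is a chain map. If $w\in\varepsilon_\sigma W$ and all $o_i\in\bar\sigma$, only $x_i=o_i$ contributes. Hence $\Psi(\sigma\otimes w)=\sigma\otimes w$.

As a retract, $C(\varepsilon)$ has no higher homology, and its $H_0$ injects into $W_\varepsilon$. It also surjects, by the definition of $W_\varepsilon$. All terms are induced from compact open subgroups, hence projective. ∎

**Proposition 2.2.** Suppose $W$ has an invariant inner product, the $\varepsilon_x$ are orthogonal projections of finite rank, and
$$\sum_\tau(1+d(\sigma,\tau))\,\|\varepsilon_\tau\varepsilon_\sigma\|<\infty\quad\text{for all }\sigma.\tag{2.1}$$
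Then the complex of coinvariants $C(\varepsilon)_H$ is exact in positive degrees. Every invariant functional on $W_\varepsilon$ has the form $w\mapsto\int_H(hw,w')\,dh$.

*Proof.* **An Euler identity.** Fix $o\in\sigma$. Given a simplex $\tau$, let $\tau'$ be the simplex that the geodesic from a point of $\tau$ towards $o$ first enters. By (P3) and (P1), $\varepsilon_\tau\varepsilon_\sigma=\varepsilon_{\tau'}\varepsilon_\sigma$.

Compute in an apartment containing $\tau'$ and $o$. A simplex $\tau'$ occurs only if $o$ lies in its affine span. It then arises exactly from those faces $\tau$ that contain every vertex at which $o$ has nonpositive barycentric coordinate. In particular, $\tau'$ does not depend on the point chosen in $\tau$. The sum of $(-1)^\tau$ over these faces is $1$ if $\tau'=\sigma$, and $0$ otherwise. Thus, after grouping the terms into finite blocks,
$$\sum_\tau(-1)^\tau\varepsilon_\tau w=w\qquad(w\in\varepsilon_\sigma W).\tag{2.2}$$

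**Cones.** Let $g_i$ be the projection to the ball of radius $i\delta/2$ about the barycenter of $\tau$. The maps $v\circ g_i:\mathcal B'\to\mathcal B$ are simplicial, and consecutive ones are contiguous. Sum their prism operators and compose with $\mathrm{sd}$. This gives an equivariant family of operators $k_\tau$ with $\partial k_\tau+k_\tau\partial=1$ in positive degrees. The $i$-th prism vanishes inside the $i$-th ball, so $\|k_\tau\sigma\|_1\ll1+d(\sigma,\tau)$.

**The contraction.** Give $C(\varepsilon)$ the $\ell^1$-norm. In the formula for $\Psi'$, each $x_k$ occurs in boundedly many nonzero terms, each of norm at most $\|\varepsilon_{x_k}w\|$. By (2.1), it follows that $\|\Psi(\rho\otimes w)\|_1\ll\|w\|$ for $w\in\varepsilon_\tau W$, uniformly in the simplices $\rho$ and $\tau$. Hence
$$K(\sigma\otimes w)=\sum_\tau(-1)^\tau\,\Psi(k_\tau\sigma\otimes\varepsilon_\tau w)$$
converges absolutely in the $\ell^1$-completion. By (2.2), $\partial K+K\partial=1$ in positive degrees.

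By unitarity, the map from $C(\varepsilon)$ to the finite-dimensional complex $C(\varepsilon)_H$ is bounded. So it extends to the completion, and $K$ descends to a contraction in positive degrees.

Finally, let $l$ be an invariant functional, and write $l\circ\varepsilon_\tau=(\cdot,w_\tau)$ with $w_\tau\in\varepsilon_\tau W$. By (2.1) and (2.2), $l(w)=\sum_\tau(-1)^\tau(w,w_\tau)$. Take $w'=\sum_{\tau\bmod H}(-1)^\tau w_\tau/\operatorname{vol}(H_\tau)$. ∎

## 3. Idempotents on the twisted Jacquet module

Let $V$ be the space of $\pi$, and let $j:V\to W=V_{U,\xi}$ be the twisted Jacquet quotient. This functor is exact, so $\operatorname{Ext}^i_R(\pi,\chi\xi)=\operatorname{Ext}^i_H(W,\chi)$.

Put $\mathfrak q=\bigoplus_{i\le0}\mathfrak g(i)$, $\mathfrak z=\ker\operatorname{ad}f$, $\mathfrak y=\mathfrak q\cap[e,\mathfrak g]$ and $E=\ker\operatorname{ad}e$. Then
$$\mathfrak q=\mathfrak z\oplus\mathfrak y,\qquad E=(\mathfrak y\oplus\mathfrak u)^\perp\cong\mathfrak z^*,\qquad\mathfrak g=E\oplus[f,\mathfrak g].$$
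The form $\omega(X,X')=\langle f,[X,X']\rangle$ has radical $\mathfrak z$. It vanishes on $\mathfrak q$ and on $\mathfrak u$, and pairs $\mathfrak y$ perfectly with $\mathfrak u$. The operator $\kappa=\varpi^2\operatorname{Ad}\lambda(\varpi)$ fixes $f$, contracts $E$, and commutes with $H$.

### Lattices

By [La, Theorem 2.2.1], every rational representation of $H$ carries an equivariant family of norms $|\cdot|_x$, $x\in\mathcal B$, of the following kind. On each apartment, $|\sum a_ib_i|_x=\max|a_i|q^{l_i(x)}$ for some basis $b_i$ and affine functions $l_i$.

Choose such norms on the graded pieces of $\mathfrak z$ and $\mathfrak y$. Let $\mathfrak z_x$ and $\mathfrak y_x$ be the sums of the open unit balls, and let $E_x$ and $\mathfrak u_x$ be their dual lattices. We use three properties.

- The lattices are constant on the simplices of a suitable triangulation, and $\mathfrak z_\sigma\subset\mathfrak z_\tau$ if $\sigma$ is a face of $\tau$.
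- Along a geodesic, each family has the form $\bigoplus\varpi^{k_i(x)}\mathcal Ob_i$ with monotone $k_i$.
- By cocompactness, $\mathfrak g_x=\mathfrak z_x\oplus\mathfrak y_x\oplus\mathfrak u_x$ satisfies $[\mathfrak g_x,\mathfrak g_x]\subset\varpi^{-C}\mathfrak g_x$ for a fixed $C$, and $\mathfrak g_y\subset\varpi^{-C}\mathfrak g_x$ when $d(x,y)\le1$.

For integers $n\ge c$, put
$$\Lambda_{x,n}=\operatorname{Ad}\lambda(\varpi)^{-n}\bigl(\varpi^{2n-c}\mathfrak z_x\oplus\varpi^n\mathfrak y_x\oplus\varpi^n\mathfrak u_x\bigr),\qquad E_{x,n}=\kappa^{-n}\varpi^cE_x .$$
Then $[\Lambda_{x,n},\Lambda_{x,n}]\subset\varpi^{c-C}\Lambda_{x,n}$, and $E_{x,n}$ is dual to the $\mathfrak z$-component. As $n$ grows, the $\mathfrak u$-component increases to $\mathfrak u$ and the $\mathfrak q$-component decreases to $0$.

Fix a large integer $A$. **We always take $c$ large in terms of $A$.** A *box* is a lattice $\Lambda=\Lambda^{\mathfrak z}\oplus\Lambda^{\mathfrak y}\oplus\Lambda^{\mathfrak u}$, with $\Lambda^{\mathfrak u}$ dual to $\Lambda^{\mathfrak y}$, that lies between $\varpi^{A}\Lambda_{x,n}$ and $\varpi^{-A}\Lambda_{x,n}$ for some $x$ and $n$.

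Let $\Lambda$ be a box, and let $a\ge\operatorname{val}(2)$ be bounded in terms of $A$. Since $\omega(\Lambda,\Lambda)\subset\mathcal O$, the Campbell–Hausdorff formula gives the following facts.

- Every lattice between $\varpi^a\Lambda$ and $\varpi^{-a}\Lambda$ exponentiates to a compact open subgroup.
- The exponential preserves measure and identifies $\varpi^{-a}\Lambda/\varpi^a\Lambda$ with the corresponding quotient group.
- The function $\eta(e^X)=\psi\langle f,X\rangle$ is a character of $\exp(\varpi^a\Lambda)$, and
$$\eta(e^Xe^{X'}e^{-X}e^{-X'})=\psi(\omega(X,X'))\qquad(X,X'\in\varpi^{-a}\Lambda).\tag{3.1}$$

Put $U_\Lambda=\exp\Lambda^{\mathfrak u}$ and $Q_\Lambda=\exp\Lambda^{\mathfrak q}$. Then $\exp\Lambda=U_\Lambda Q_\Lambda$. This group is abelian modulo $\ker\eta$, so $uq\mapsto\xi(u)$ is a character of it. Let $p_\Lambda$ be the corresponding finite-rank projector on $V$, and write $p_{x,n}$ when $\Lambda=\Lambda_{x,n}$. Put $i(\Lambda,\Lambda')=[U_{\Lambda'}:U_\Lambda\cap U_{\Lambda'}]$.

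**Lemma 3.1.** Let $\Lambda,\Lambda',\Lambda''$ be boxes with $\Lambda''^{\mathfrak q}\subset\Lambda'^{\mathfrak q}$ and $\Lambda''^{\mathfrak u}\subset\varpi^{-a}\Lambda'^{\mathfrak u}$. Then
$$i(\Lambda,\Lambda'')\,p_\Lambda p_{\Lambda''}p_{\Lambda'}=i(\Lambda,\Lambda')\,p_\Lambda p_{\Lambda'} .$$

*Proof.* The triple product is the average of $\xi(u)^{-1}p_\Lambda up_{\Lambda'}$ over $u=e^Z\in U_{\Lambda''}$. For $Y\in\Lambda^{\mathfrak y}\cap\Lambda'^{\mathfrak y}$, both projectors absorb $e^Y$. Move $e^Y$ past $u$, using (3.1) for $\Lambda'$. This shows that the term vanishes unless $Z$ lies in the dual lattice $\Lambda^{\mathfrak u}+\Lambda'^{\mathfrak u}$.

That condition means $u\in(U_\Lambda\cap U_{\Lambda''})U_{\Lambda'}$, and then the term equals $p_\Lambda p_{\Lambda'}$. These $u$ make up the fraction $i(\Lambda,\Lambda')/i(\Lambda,\Lambda'')$ of $U_{\Lambda''}$. ∎

Define $r_\Lambda:W\to p_\Lambda V$ by
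$$r_\Lambda(jv)=i(\Lambda,\Lambda')\,p_\Lambda v\qquad(v\in p_{\Lambda'}V).\tag{3.2}$$
To see that this is well defined, note that $W=\varinjlim_np_{x,n}V$ for each $x$, with transition maps $p_{x,n+1}$. Lemma 3.1 defines $r_\Lambda$ on this limit. Taking $\Lambda''=\Lambda_{x,n+A}$, it also gives (3.2) for every box $\Lambda'$ between $\varpi^{\pm A}\Lambda_{x,n}$. These include the $\Lambda_{y,n}$ with $d(x,y)\le1$, so the result is independent of $x$.

We have $r_\Lambda j=1$ on $p_\Lambda V$. Thus $\varepsilon_\Lambda=jr_\Lambda$ is an idempotent with image $j(V^{Q_\Lambda})\cong p_\Lambda V$. For $\Lambda=\Lambda_{x,n}$, call it $\varepsilon_{x,n}$ and call its image $W_{x,n}$. These finite-dimensional spaces increase to $W$ as $n\to\infty$.

### Local structure

Fix $o\in\mathcal B$ and $\Lambda=\Lambda_{o,n}$. Consider the box $\Lambda^\sharp=\varpi^A\Lambda^{\mathfrak q}\oplus\varpi^{-A}\Lambda^{\mathfrak u}$, and put $W^\sharp=\varepsilon_{\Lambda^\sharp}W$. By (3.1), the operators $e^\zeta$ give an action of $\varpi^{-A}\Lambda^{\mathfrak z}/\varpi^A\Lambda^{\mathfrak z}$ on $p_{\Lambda^\sharp}V\cong W^\sharp$. Hence
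$$W^\sharp=\bigoplus_{\mathcal Y\in\varpi^{-A}E_{o,n}/\varpi^AE_{o,n}}W_{\mathcal Y},$$
where $\zeta$ acts on $W_{\mathcal Y}$ by $\psi\langle\mathcal Y,\zeta\rangle$. Let $P_{\mathcal Y}$ be the projector of $W^\sharp$ onto $W_{\mathcal Y}$.

**Lemma 3.2.** If a box $\Lambda'$ lies between $\varpi^{\pm A}\Lambda$, then $\varepsilon_{\Lambda'}$ is $\varepsilon_{\Lambda^\sharp}$ followed by averaging over $\Lambda'^{\mathfrak z}$. In particular, when $\Lambda'=\Lambda_{x,n'}$,
$$W_{x,n'}=\bigoplus_{\mathcal Y\subset E_{x,n'}}W_{\mathcal Y}.\tag{3.3}$$

*Proof.* For $v\in p_{o,N}V$ with $N$ large, we have $p_{\Lambda'}p_{\Lambda^\sharp}v=p_{\Lambda'}v$, and the indices in (3.2) multiply. So $\varepsilon_{\Lambda'}=\varepsilon_{\Lambda'}\varepsilon_{\Lambda^\sharp}$.

Now let $v\in p_{\Lambda^\sharp}V$. Then $\varepsilon_{\Lambda'}jv$ is $[U_{\Lambda^\sharp}:U_{\Lambda'}]$ times the average of $j(e^Ye^\zeta v)$ over $Y\in\Lambda'^{\mathfrak y}$ and $\zeta\in\Lambda'^{\mathfrak z}$. If $Y\notin\varpi^A\Lambda^{\mathfrak y}$, then $U_{\Lambda^\sharp}$ acts on $e^Ye^\zeta v$ by a character other than $\xi$, so $j$ kills it. Finally, $[\Lambda'^{\mathfrak y}:\varpi^A\Lambda^{\mathfrak y}]=[U_{\Lambda^\sharp}:U_{\Lambda'}]$ by duality. ∎

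**Proposition 3.3.** For each $n\ge c$, the $\varepsilon_{x,n}$ form a consistent system.

*Proof.* Lemma 3.2 gives (P1) and (P2). Let $z\in[x,y]$, and drop $n$ from the notation. Monotonicity of the exponents gives
$$\Lambda_z=(\Lambda_z\cap\Lambda_x)+(\Lambda_z\cap\Lambda_y),\qquad i(\Lambda_x,\Lambda_z)\,i(\Lambda_z,\Lambda_y)=i(\Lambda_x,\Lambda_y).$$
Comparing volumes, we get $\exp\Lambda_z=\exp(\Lambda_z\cap\Lambda_x)\exp(\Lambda_z\cap\Lambda_y)$. The characters agree on intersections, so $p_xp_zp_y=p_xp_y$. Now (3.2) gives (P3). ∎

## 4. A Kirillov formula

Let $\gamma\in H$ be semisimple and fix $o\in\mathcal B$ with $\gamma o=o$. The triple lies in $\mathfrak g^\gamma$. A nilpotent orbit $O\subset\mathfrak g^\gamma$ meets the Slodowy slice $f+E^\gamma$ transversally, in a symplectic submanifold [GG]. Let $\nu_O$ be its Liouville measure, translated to $E^\gamma$. Then
$$\nu_O(\kappa^{-1}S)=q^{\dim O-2\dim\mathfrak u^\gamma}\nu_O(S).\tag{4.1}$$
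Near the origin, the map
$$(\mathfrak y\oplus\mathfrak u)^\gamma\times E^\gamma\to\mathfrak g^\gamma,\qquad(Z,Y)\mapsto\operatorname{Ad}(e^Z)(f+Y),\tag{4.2}$$
is an analytic isomorphism. It carries $dZ\otimes\nu_O$ to $\mu_O$, where $dZ$ is self-dual for $\omega$. Indeed, the directions $[Z,f+Y]$ are symplectically orthogonal to the slice, and the Pfaffian and Jacobian factors have constant absolute value near the origin. In particular $\nu_O$, like $\mu_O$, is a Radon measure.

**Lemma 4.1.** Let $\Phi\in C_c^\infty(\mathfrak h^\gamma\times E^\gamma)$ vanish wherever $[X,Y]=0$. Then, for large $n$ and all $X$,
$$\int\Phi(X,\kappa^nY)\,\psi\langle X,Y\rangle\,d\nu_O(Y)=0 .$$

*Proof.* Up to a constant, the integral is $\int\Phi(X,Y)\psi(\varpi^{-2n}\langle X,Y\rangle)\,d\nu_O$. After applying a fixed power of $\kappa$, we may use (4.2) to write it as an integral against the invariant measure $\mu_O$.

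At a point of the support, choose $\zeta\in\mathfrak z^\gamma$ with $\langle[Y,X],\zeta\rangle\ne0$. By transversality, choose $Z\in(\mathfrak y\oplus\mathfrak u)^\gamma$ with $[\zeta+Z,f+Y]\in E$. The derivative of the phase along $\zeta+Z$ is $\langle[Y,X],\zeta\rangle\ne0$. Averaging along this one-parameter subgroup kills the integral near that point once $n$ is large. Compactness of the support finishes the proof. ∎

Put $\mu=\sum_Oc_{\pi,O}(\gamma)\mu_O$, $\nu=\sum_Oc_{\pi,O}(\gamma)\nu_O$, and $T_X=\operatorname{ad}X/(e^{\operatorname{ad}X}-1)$.

**Proposition 4.2.** There is a compact open neighborhood $\Omega_0$ of $0$ in $\mathfrak h^\gamma$ such that the following hold, uniformly for $h=\gamma e^X$ with $X\in\Omega_0$.

(a) If $A$, then $c$, then $n$ are sufficiently large, then
$$\operatorname{tr}(hP_{\mathcal Y}\mid W^\sharp)=D^U(\gamma)\int_{T_X^{-1}\mathcal Y}\psi\langle X,Y\rangle\,d\nu(Y).$$

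(b) Let $x\in\mathcal B$. If $c$, then $n$ are sufficiently large, and $hx=x$, then
$$\operatorname{tr}(h\mid W_{x,n})=D^U(\gamma)\int_{E_{x,n}}\psi\langle X,Y\rangle\,d\nu(Y).$$

*Proof.* First choose a large integer $k$, depending on $\gamma$ and $o$. Then choose $\Omega_0$ small in terms of $k$ and $\pi$, and take $A\ge k$. With $\Lambda=\Lambda_{o,n}$, put
$$\Lambda'=\varpi^{-A}\Lambda^{\mathfrak z}\oplus\varpi^k\Lambda^{\mathfrak y}\oplus\varpi^k\Lambda^{\mathfrak u}.$$
For $Y_0\in\mathcal Y$, the function $e^Z\mapsto\psi\langle f+Y_0,Z\rangle$ is a character of $\exp\Lambda'$. Let $p'$ be its projector. We compute $\operatorname{tr}(hp'\mid V)$ in two ways.

Let $\mathrm{pr}$ be the projection onto $\mathfrak g^\gamma$ along $(1-\gamma)\mathfrak g$, and put
$$b=q^{2k\dim\mathfrak u^\gamma}\big/[\mathrm{pr}\,\mathfrak u_o:\mathfrak u_o\cap\mathfrak u^\gamma].$$

**Step 1: counting.** Let $V''\subset p'V$ be the subspace fixed by $\exp(\varpi^{-k}\Lambda^{\mathfrak y})$. Apply Lemma 3.2 to the box $\varpi^A\Lambda^{\mathfrak z}\oplus\varpi^{-k}\Lambda^{\mathfrak y}\oplus\varpi^k\Lambda^{\mathfrak u}$. It shows that $j$ maps $V''$ isomorphically onto $W_{\mathcal Y}$. By (3.1),
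$$p'V=\bigoplus_{Z\in\varpi^{-k}\Lambda^{\mathfrak u}/\varpi^k\Lambda^{\mathfrak u}}e^ZV''.$$
If $h\mathcal Y=\mathcal Y$, then $h$ permutes these summands. Since $h$ preserves $\xi$, each fixed summand contributes $\operatorname{tr}(h\mid V'')$. For $k$ large and $X$ small, the number of fixed summands is
$$\bigl|\mathfrak u_o/((1-\gamma)\mathfrak u_o+\varpi^{2k}\mathfrak u_o)\bigr|=b/D^U(\gamma).$$
Therefore
$$\operatorname{tr}(hp')=b\,D^U(\gamma)^{-1}\operatorname{tr}(hP_{\mathcal Y}).\tag{4.3}$$
If $h\mathcal Y\ne\mathcal Y$, both traces vanish, so (4.3) still holds.

**Step 2: linearization.** Every $g$ near $\gamma$ is uniquely $e^{Z}\gamma e^{\rho(g)}e^{-Z}$ with small $Z\in(1-\gamma)\mathfrak g$ and $\rho(g)\in\mathfrak g^\gamma$. There $\Theta_\pi=\hat\mu\circ\rho$, and
$$\rho(he^Z)=X+T_X^*\,\mathrm{pr}(Z+B(Z)),\qquad B(Z)=O(|Z|^2),$$
with $B$ analytic and the bound uniform in $X$.

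Conjugate by $\lambda(\varpi)^n$, which commutes with $h$. The lattice $\Lambda'$ becomes a lattice between $\varpi^{2n}\mathfrak g_o$ and $\varpi^{n+k}\mathfrak g_o$. The element $f+Y_0$ becomes one of size $O(q^{2n})$. On this lattice $B=O(q^{-2n-2k})$. So for large $k$, the map $Z\mapsto Z+B(Z)$ is a measure-preserving bijection of the lattice that preserves the character. We may therefore drop $B$.

Fourier inversion, after conjugating back, gives
$$\operatorname{tr}(hp')=\int_{\{Y\in\mathfrak g^\gamma:\ T_XY\in f+Y_0+\Lambda'^\perp\}}\psi\langle X,Y\rangle\,d\mu(Y),$$
where $\Lambda'^\perp$ is the dual lattice.

**Step 3: the slice.** The operator $T_X$ fixes $f$ and preserves $\Lambda'^\perp$. So the domain of integration is
$$f+(T_X^{-1}\mathcal Y\cap E^\gamma)+[f,\Delta],\qquad\Delta=\varpi^{-k}(\Lambda^{\mathfrak y}\oplus\Lambda^{\mathfrak u})\cap\mathfrak g^\gamma .$$
Apply $\kappa^n$ to bring this set close to $f$. There the nonlinear part of (4.2) is $O(|Z|(|Y|+|Z|))$. It follows that the domain is the image under (4.2) of $\Delta\times(T_X^{-1}\mathcal Y\cap E^\gamma)$. The dual of $\mathfrak y_o\cap\mathfrak y^\gamma$ is $\mathrm{pr}\,\mathfrak u_o$, so $\operatorname{vol}(\Delta)=b$.

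The phase is independent of $Z$ modulo $\mathcal O$. Its linear term vanishes, because $X$ commutes with $f$ and $[Z,X]\perp E$. The term $\frac12\omega(Z,[Z,X])$ is integral because $X$ is small. All other terms are integral because $c$ is large. Hence
$$\operatorname{tr}(hp')=b\int_{T_X^{-1}\mathcal Y}\psi\langle X,Y\rangle\,d\nu .$$
Comparison with (4.3) proves (a).

For (b), enlarge $A$ so that (3.3) applies to $W_{x,n}$, and sum (a) over $\mathcal Y\subset E_{x,n}$. This gives the integral over $T_X^{-1}E_{x,n}$. Since $T_XY=Y$ when $[X,Y]=0$, Lemma 4.1 allows us to remove $T_X$. ∎

## 5. Finiteness and vanishing

Put $\mathcal N=\{Y\in E:\ Y\perp\mathfrak h,\ f+Y\text{ nilpotent}\}$.

**Lemma 5.1.** Every $H$-invariant polynomial on $E$ without constant term vanishes on the variety $\mathcal N$. Hence every $Y\in\mathcal N(F)$ has $0$ in the closure of its $H(F)$-orbit.

*Proof.* Work over $\bar F$. The twisted cotangent bundle $\mathcal M=G\times^R(f+\mathfrak r^\perp)$ has moment map $[g,Y]\mapsto\operatorname{Ad}(g)Y$. By [GG, Lemma 2.1], the action map $U\times(f+E)\to f+\mathfrak u^\perp$ is an isomorphism. Thus
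$$f+\mathfrak r^\perp\cong U\times(f+E\cap\mathfrak h^\perp).\tag{5.1}$$
So an $H$-invariant polynomial $P$ defines a $G$-invariant function on $\mathcal M$.

By the theorem of Brion and Vinberg, a Borel subgroup has finitely many orbits on $G/R$. The zero fiber $\mathcal L$ of its moment map is therefore a finite union of twisted conormal bundles. In particular, it is isotropic.

The Hamiltonian vector field of $P$ kills the moment map, so it is tangent to every component of $\mathcal L$. By isotropy, $dP$ vanishes on each component. Thus $P$ takes finitely many values on $\mathcal L$.

Every nilpotent element is conjugate into the nilradical of the Borel subalgebra, so $P(\mathcal N)$ is finite. But $\mathcal N$ is connected and contains $0$, since the action $s^2\operatorname{Ad}\lambda(s)$ contracts it to $0$. Hence $P(\mathcal N)=\{0\}$.

The last assertion follows from Kempf's theorem that an unstable $F$-point is driven to $0$ by a cocharacter defined over $F$ [Ke]. ∎

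Put $W_n=\sum_xW_{x,n}$.

**Lemma 5.2.** If $c$, then $n$ are large, every $(H_\sigma,\chi)$-eigenvector $w\in W_{\sigma,n}$ lies in $W_{n-1}$.

*Proof.* There are finitely many orbits of simplices, so we may fix $\sigma$ and $o\in\sigma$. The vectors of $E_o$ killed by all invariants of positive degree form a compact set. By Kempf's theorem, this set is covered by finitely many lattices $\kappa E_{h_io}$ with $h_i\in H$. Choose $A$, independently of $c$ and $n$, so that all $\Lambda_{h_io,n-1}$ lie between $\varpi^{\pm A}\Lambda_{o,n}$.

Choose a small lattice $\mathfrak k\subset\mathfrak h$ such that $\exp\mathfrak k$ is a subgroup of $H_\sigma\cap\ker\chi$. We require that Proposition 4.2 with $\gamma=1$ apply to all $X\in\mathfrak k$, and that $e^X$ and $T_X$ fix every coset $\mathcal Y$.

Write $w=\sum w_{\mathcal Y}$ with $\mathcal Y\subset E_{o,n}$. Each component is fixed by $\exp\mathfrak k$. If $w_{\mathcal Y}\ne0$, then
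$$0\ne\int_{\mathfrak k}\operatorname{tr}(e^X\mid W_{\mathcal Y})\,dX=\operatorname{vol}(\mathfrak k)\,\nu\{Y\in\mathcal Y:\langle Y,\mathfrak k\rangle\subset\mathcal O\}.$$
So $\kappa^n\mathcal Y$ contains an element $Y$ with $f+Y$ nilpotent and $\langle Y,\mathfrak k\rangle\subset\varpi^{2n}\mathcal O$.

The compact sets $\kappa^n\mathcal Y$ range over a finite collection that does not depend on $n$. For large $n$, it follows that $\kappa^n\mathcal Y$ meets $\mathcal N$. By Lemma 5.1, $\mathcal Y$ then meets some $E_{h_io,n-1}$. By the choice of $A$, it is contained in that lattice. Now (3.3) gives $w_{\mathcal Y}\in W_{h_io,n-1}$. ∎

**Proof of Theorem A.** For a submodule $W'\subset W$, let $\mathcal D(W')$ be the $(H,\chi)$-coinvariants of $C(\mathcal B)\otimes W'$. Its terms are the $(H_\sigma,\chi)$-eigenspaces of $W'$, for $\sigma$ modulo $H$. The Ext groups are dual to the homology of $\mathcal D(W)$.

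Let $\mathcal D_n$ be the finite-dimensional subcomplex formed from the spaces $W_{\sigma,n}$. For large $n$, Lemma 5.2 gives
$$\mathcal D_n\subset\mathcal D_{n+1}\subset\mathcal D(W_n)\subset\mathcal D(W_{n+1}).$$
By Propositions 2.1 and 3.3, the composite of any two consecutive inclusions is a quasi-isomorphism. So the middle inclusion is surjective and injective on homology, and all three are quasi-isomorphisms. Since $\mathcal D(W)=\bigcup\mathcal D_n$, the complex $\mathcal D_n$ computes its homology for large $n$. ∎

For an invariant locally constant function $\varphi$ on the compact elements of $H$, put
$$I_{c,n}(\varphi)=\sum_{\sigma\bmod H}\frac{(-1)^\sigma}{\operatorname{vol}(H_\sigma)}\int_{H_\sigma}\varphi(h)\operatorname{tr}(h\mid W_{\sigma,n})\,dh .$$
We have shown that
$$\operatorname{EP}(\pi)=I_{c,n}(\chi^{-1})\quad\text{for }c\text{ large and then }n\text{ large}.\tag{5.2}$$

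**Proof of Theorem B.** For $v\in p_\Lambda V$ and $v'\in p_{\Lambda'}V$, set
$$(jv,jv')=\operatorname{vol}(U_\Lambda U_{\Lambda'})\,(v,v')=\operatorname{vol}(U_\Lambda)\,(v,r_\Lambda jv').$$
By (3.2), this is a well-defined inner product on $W$, for which the $\varepsilon_\Lambda$ are orthogonal projections. It equals the regularized integral $\lim_n\int_{U_{\Lambda_{x,n}}}(uv,v')\,\xi(u)^{-1}du$. The $H$-modules $\mathfrak g(i)$ and $\mathfrak g(-i)$ are both isomorphic and dual. So $H$ preserves Haar measure on $U$, and the inner product is $H$-invariant.

It remains to verify (2.1). Let $s$ lie in a maximal split torus of $H$. For an $H$-module $N$, put $\beta_N(s)=\prod_\alpha\max(1,|\alpha(s)|)$, the product over its weights with multiplicity. Harish-Chandra's estimates give
$$\Xi^G(s)\ll\beta_{\mathfrak g}(s)^{-1/2}(1+d(o,so))^{C'},\qquad\Xi^M(s)\gg\beta_{\mathfrak m}(s)^{-1/2}.$$
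By the Cartan decomposition, write $h=k_1sk_2$ with $k_1,k_2$ in a fixed compact set. For fixed simplices $\sigma$ and $\tau$, the volume factor attached to $h\tau$ and $\sigma$ is $\ll\beta_{\mathfrak u}(s)$. Tempered coefficients are $\ll\Xi^G$, and $\beta_{\mathfrak g}=\beta_{\mathfrak m}\beta_{\mathfrak u}^2$. Therefore
$$\|\varepsilon_{h\tau,n}\varepsilon_{\sigma,n}\|\ll\beta_{\mathfrak m}(s)^{-1/2}(1+d(o,so))^{C'} .$$
The double coset of $s$ has volume $\asymp\beta_{\mathfrak h}(s)$. Strong temperedness thus makes $\beta_{\mathfrak h}\beta_{\mathfrak m}^{-1/2}$ summable over the cocharacter lattice. Its logarithm is linear on each cone of a rational fan, so it decays exponentially. This proves (2.1).

Proposition 2.2, applied to $W\otimes\chi^{-1}$, shows that $\mathcal D_n$ is exact in positive degrees. It also represents each functional by a coefficient integral on $W_n$. The same estimate makes that integral converge on all of $W$. The two functionals agree there, because $W_n$ surjects onto the coinvariants of $W$. ∎

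## 6. The index formula

Fix a compact semisimple $\gamma\in H$, and put $L=G_\gamma$ and $H_\gamma=(H\cap L)^\circ$. Write $\mathfrak h^\gamma=\mathfrak t_L\oplus\mathfrak h'$, with $\mathfrak h'$ stable under $Z_H(\gamma)$. Let $r(X)$ be the spectral radius of $\operatorname{ad}X$ on $\mathfrak g^\gamma$. It is a norm on each Cartan subalgebra of $\mathfrak h'$.

Let $\Omega$ be the product of a small invariant lattice in $\mathfrak t_L$ with a small set $\{r\le q^{-2N}\}\subset\mathfrak h'$. Then $\Omega\subset\operatorname{Ad}(H_\gamma)\Omega_0$. By Harish-Chandra descent [HC], the map
$$H\times^{Z_H(\gamma)}\Omega\to H,\qquad(h,X)\mapsto h\gamma e^Xh^{-1},\tag{6.1}$$
is an isomorphism onto an open and closed set, with Jacobian $D^H(\gamma)$. Pull back the compact groups $H_\sigma$ under this map. It follows that each set $\{X\in\Omega:\gamma e^X\sigma=\sigma\}$ is compact, and that it is nonempty for only finitely many $H_\gamma$-orbits of $\sigma$.

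### An Euler class

Put $\mathcal Z=\{(X,Y)\in\Omega\times(\mathcal N\cap E^\gamma):[X,Y]=0\}$. For $\Phi\in C_c^\infty(\Omega\times E^\gamma)$, let $[\Phi]$ be the class of its restriction in the coinvariants $C_c^\infty(\mathcal Z)_{H_\gamma}$. Put
$$S_n(\Phi,O)=\iint\Phi(X,\kappa^nY)\,\psi\langle X,Y\rangle\,d\nu_O(Y)\,dX .$$

**Lemma 6.1.** If $[\Phi]=0$, then $S_n(\Phi,O)=0$ for large $n$.

*Proof.* Since $S_n$ is invariant, we may assume that $\Phi$ vanishes on $\mathcal Z$. Partition its support into small product sets. On each of them, either $f+Y$ is never nilpotent, or $Y$ is never orthogonal to $\mathfrak h^\gamma$, or $[X,Y]$ is never zero. In the first case the measure vanishes. In the second, the $X$-integral vanishes for large $n$. In the third, Lemma 4.1 applies. ∎

An *admissible family* assigns equivariantly to each $z\in\Omega\times E^\gamma$ a subcomplex $\mathcal C(z)\subset\mathcal B$, subject to two conditions:

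- the sets $\{z:\sigma\subset\mathcal C(z)\}$ are compact open, and are nonempty for only finitely many $H_\gamma$-orbits of $\sigma$;
- $\mathcal C(z)$ is nonempty and convex for $z\in\mathcal Z$.

Normalize the measure on $H_\gamma$ to match $dX$. The *Euler function* of the family is
$$\Phi_{\mathcal C}(z)=\sum_{\sigma\bmod H_\gamma}\frac{(-1)^\sigma}{\operatorname{vol}(H_\gamma\cap H_\sigma)}\,\mathbf 1[\sigma\subset\mathcal C(z)].$$

**Lemma 6.2.** The class $[\Phi_{\mathcal C}]$ does not depend on the admissible family. It is zero if $T_L$ is not anisotropic.

*Proof.* Consider the complex $\bigoplus_\sigma\sigma\otimes C^\infty(\{z\in\mathcal Z:\sigma\subset\mathcal C(z)\})$. Its terms are finitely generated projective $H_\gamma$-equivariant $C_c^\infty(\mathcal Z)$-modules. Its stalk at $z$ is the chain complex of $\mathcal C(z)$, so it resolves $C_c^\infty(\mathcal Z)$.

A map $B$ between such modules has matrix entries $B_{\sigma\tau}\in C_c^\infty(\mathcal Z)$. For an endomorphism, put
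$$\operatorname{Tr}B=\sum_{\sigma\bmod H_\gamma}[B_{\sigma\sigma}]/\operatorname{vol}(H_\gamma\cap H_\sigma).$$
Then $\operatorname{Tr}(BB')=\operatorname{Tr}(B'B)$. Indeed, both equal the sum of $[B_{\sigma\tau}B'_{\tau\sigma}]/\operatorname{vol}(H_\gamma\cap H_\sigma\cap H_\tau)$ over the orbits of pairs $(\sigma,\tau)$. So the alternating trace is a homotopy invariant. On the identity it equals $[\Phi_{\mathcal C}]$. Any two projective resolutions are homotopy equivalent, which proves the first claim.

A noncompact $t\in T_L$ is central in $H_\gamma$ and acts trivially on $\mathcal Z$. It gives a chain map lifting the identity, which is therefore homotopic to the identity. It fixes no simplex, so its traces vanish. ∎

The family
$$\mathcal C(X,Y)=\{x:\ \gamma e^Xx=x,\ Y\in\varpi^cE_x\}$$
is admissible. Indeed, for $(X,Y)\in\mathcal Z$, the closed convex set $\{x:Y\in\varpi^cE_x\}$ is nonempty by Lemma 5.1. It is stable under the compact element $\gamma e^X$, so it contains a fixed point.

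The families $\mathcal C(X,\kappa Y)$, $\mathcal C(\varpi^2X,Y)$ and $\mathcal C(X+X_0,Y)$, with $X_0\in\Omega\cap\mathfrak t_L$, are admissible for the same reason. Let $\phi$ be an invariant locally constant function on $\Omega$. We compare each of these three families with $\mathcal C$, using Lemmas 6.1 and 6.2.

1. For large $n$, the number $J(\phi,O)=S_n(\phi\,\Phi_{\mathcal C},O)$ is independent of $n$. The same lemmas show that it is independent of $c$ and depends on $\gamma$ only through $L$. It vanishes unless $T_L$ is anisotropic.
2. Substitute $(\varpi^2X,\kappa^{-1}Y)$ for $(X,Y)$ in $S_{n+1}$. This preserves the phase, so (4.1) gives
$$J(\phi(\varpi^{-2}\,\cdot),O)=q^{\dim O-2\dim(R\cap L)}J(\phi,O).\tag{6.2}$$
3. The functional $J(\cdot,O)$ is invariant under translation by $X_0$. This is because $X_0$ is orthogonal to $f$ and to all nilpotent elements of $\mathfrak g^\gamma$.

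Put $\delta_O=2\dim(R\cap L)-2\dim T_L-\dim O$. When $T_L$ is anisotropic,
$$\delta_O\ge0,\quad\text{with equality exactly when }L\text{ is relevant and }O\text{ is regular}.\tag{6.3}$$
To see this, recall that $R$ has finitely many orbits on the flag variety of $G$. Since $\gamma$ is semisimple, comparing tangent spaces shows that the $(R\cap L)$-orbits are open in the $\gamma$-fixed locus of each $R$-orbit. So $R\cap L$ has finitely many orbits on the flag variety of $L$, on which $T_L$ acts trivially. That variety has half the dimension of a regular orbit, and a rational regular nilpotent orbit exists exactly when $L$ is quasi-split. This proves (6.3).

Give $\mathfrak t_L$ the measure matching $\operatorname{vol}(T_L)=1$. By translation invariance and (6.2), there is a constant $a_L(O)$ with
$$J(\phi_0\otimes\mathbf 1_{r\le q^{-2N}},O)=q^{-N\delta_O}\,a_L(O)\int_{\mathfrak t_L}\phi_0\tag{6.4}$$
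for all large $N$ and all locally constant $\phi_0$ supported near $0$. This defines the constants of Theorem C.

### Proof of Theorem C

Let $\varphi$ be supported in the image of (6.1). Apply (6.1) to $I_{c,n}(\varphi)$, and regroup the simplices by $H_\gamma$-orbits. This gives
$$I_{c,n}(\varphi)=\frac{D^H(\gamma)}{[Z_H(\gamma):H_\gamma]}\sum_{\sigma\bmod H_\gamma}\frac{(-1)^\sigma}{\operatorname{vol}(H_\gamma\cap H_\sigma)}\int_{\{X\in\Omega:\,\gamma e^X\sigma=\sigma\}}\varphi(\gamma e^X)\operatorname{tr}(\gamma e^X\mid W_{\sigma,n})\,dX .$$
Each domain is covered by finitely many $H_\gamma$-conjugates of $\Omega_0$. So Proposition 4.2(b) applies. For $c$ and then $n$ large, it gives
$$I_{c,n}(\varphi)=\frac{D^R(\gamma)}{[Z_H(\gamma):H_\gamma]}\sum_Oc_{\pi,O}(\gamma)\,J(\varphi(\gamma e^{\,\cdot}),O).\tag{6.5}$$
Finitely many images of maps (6.1) cover the compact elements of $H$. Thus $I_{c,n}(\varphi)$ has a stable value $I(\varphi)$ for every $\varphi$.

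We show by induction on $d$ that $I(\varphi)$ equals the right side of Theorem C, with $\varphi$ in place of $\chi^{-1}$, whenever $\dim G_t\le d$ for all semisimple $t$ in the support of $\varphi$. For $d<\operatorname{rank}G$ we have $\varphi=0$. In general, split
$$\varphi=\varphi\,\mathbf 1_{\ell_d>q^{-2N}}+\varphi\,\mathbf 1_{\ell_d\le q^{-2N}} .$$
The induction hypothesis applies to the first term.

For the second, a partition of unity reduces us to a neighborhood of an element $\gamma$ with $\dim G_\gamma=d$. There $\ell_d(\gamma e^X)=r(X)$. For large $N$ the function has the form appearing in (6.4). By (6.3)–(6.5), its contribution tends to $0$ as $N\to\infty$ unless $L$ is relevant. If $L$ is relevant, it tends to
$$\frac{D^R(\gamma)}{[Z_H(\gamma):H_\gamma]}\sum_{O\text{ regular}}a_L(O)\,c_{\pi,O}(\gamma)\int_{\Omega\cap\mathfrak t_L}\varphi(\gamma e^X)\,dX .$$
Both $D^R$ and the germs are locally constant on $L^\natural$. Moreover, $\gamma$ has $w_L/[Z_H(\gamma):H_\gamma]$ conjugates in $L^\natural$. So this limit is the term of Theorem C belonging to $L$. The induction is complete, and (5.2) gives the formula.

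Finally, suppose $L$ is relevant and $H_\gamma=T_L$. Then $f$ is regular in $\mathfrak g^\gamma$, and by Kostant's theorem it is the only nilpotent element of its slice. So $\nu_O$ is the unit mass at $0$ if $f\in O$, and is zero otherwise. The integral of $\phi\,\Phi_{\mathcal C}(\cdot,0)$ equals $\int\phi$, because each fixed set $\mathcal B^{\gamma e^X}$ is a finite contractible complex. This gives the stated values of $a_L(O)$. ∎

## 7. The Wan–Zhang models

**Proof of Theorem D.** The triple has weighted Dynkin diagram $(2,0,2,2,0,2,0)$. The Levi $M$ has type $A_1^3$, and $H$ maps diagonally to $M^{\rm ad}=\mathrm{PGL}_2^3$. The model is strongly tempered [WZ1]. Under $H\times F_4$,
$$\mathfrak g=\mathfrak h\oplus\mathfrak f_4\oplus(\mathfrak h\otimes\mathbf{26}),$$
and the triple is principal in $\mathfrak f_4$.

**The relevant subgroups.** Let $T\subset H$ be a maximal torus, with root $\alpha$. The nonzero weights of $T$ on $\mathfrak g$ are $\pm\alpha$. Each has multiplicity $27$ on $\mathfrak g$, $3$ on $\mathfrak m$, and $12$ on $\mathfrak u$.

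So for $t\in T\setminus\{1\}$, the group $G_t$ is $L=Z_G(T)$. It has type $E_6$, center $T$, and Borel subgroup $Z_M(T)\,(U\cap L)$. It is relevant exactly when $T$ is anisotropic, and then $w_L=2$.

Its regular nilpotent orbits are parametrized by $\ker(H^1(F,T)\to H^1(F,L))$. This kernel is trivial, because $H^1(F,T)$ has order $2$ and the isogeny $T\to L/L_{\rm der}$ has odd degree. By Theorem C, $a_L=1$.

The remaining candidate is $L=G$, for which $\dim R=63$ is the dimension of the flag variety. It is relevant for the split form. The quaternionic form is not quasi-split, since its Levi $M$ is not.

**Convergence.** For small $X\in\mathfrak t$ we have $D^R(e^X)=|\alpha(X)|^{26}$. Under $X\mapsto\varpi^2X$, the regular germ of $\hat\mu_O$ at $X$ is multiplied by $q^{\dim O-72}$. So the integrals of absolute values over successive shells scale by $q^{\dim O-126}$, which is less than $1$ for nonregular $O$.

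For regular $O$, the function $\hat\mu_O$ is the germ at $1$ of the principal series $\pi_0=\operatorname{Ind}_B^G1$. The character of $\pi_0$ is supported on the conjugates of the split torus. It therefore vanishes near every $t\in T$ with $\alpha(t)\notin F$. This proves absolute convergence. Since $c_{\pi_0}(1)=1$, it also shows that $a_G=\operatorname{EP}(\pi_0)$.

**The constant $a_G$.** Filter $\pi_0$ by the finitely many $R(F)$-orbits on the flag variety. The open orbit is the product of $U$ with the set of triples of distinct points of $\mathbb P^1$. The group $R$ acts on it simply transitively, so it contributes $1$.

By Shapiro's lemma, the orbit of any other point $y$ contributes the Euler characteristic of a character of its stabilizer $R_y$. This group lies in a split Borel subgroup $B_y$. The contribution vanishes if $R_y$ contains a nontrivial torus, or if $\xi$ is nontrivial on its unipotent radical. So it suffices to show that the points $y$ with $R_y^\circ$ unipotent and $f\perp\mathfrak r_y$ form a single geometric orbit, which must then be the open one.

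Give $E\cap\mathfrak g(2i)$ degree $i+1$. The exponents of $F_4$ are $1,5,7,11$, and $\mathbf{26}=\mathbf 9\oplus\mathbf{17}$ under its principal $\mathfrak{sl}_2$. Hence $E\cap\mathfrak h^\perp$ consists of four trivial $H$-modules, of degrees $2,6,8,12$, and two copies of $\mathfrak h$, of degrees $5$ and $9$. Its ring of invariants is polynomial, with degrees
$$2,\ 6,\ 8,\ 12,\ 10,\ 14,\ 18 .$$
These are exactly the degrees of $E_7$.

The map $(E\cap\mathfrak h^\perp)/\!/H\to\mathfrak g/\!/G$ induced by $Y\mapsto f+Y$ is homogeneous. By Lemma 5.1 its zero fiber is a point, so it is finite. As the degrees agree, it is an isomorphism. Pairs of vectors in $\mathfrak h$ with a given nondegenerate Gram matrix form one geometric $H$-orbit. By (5.1), a generic adjoint orbit therefore meets $f+\mathfrak r^\perp$ in a single $R$-orbit.

Fix a generic element $X$ of the abstract Cartan algebra. For $y$ as above, the functional $f$ on $\mathfrak r$ and the functional $X$ on $\mathfrak b_y$ both vanish on $\mathfrak r\cap\mathfrak b_y$. So they have a common extension $Y\in(f+\mathfrak r^\perp)\cap\mathfrak b_y$. The pair $(Y,X)$ determines $y$, and all such $Y$ are $R$-conjugate. Hence all such $y$ are $R$-conjugate. This gives $a_G=1$, and Theorems B and C finish the proof. ∎

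Wan and Zhang proved strong multiplicity one on tempered Vogan packets of $E_7$ under two hypotheses: this multiplicity formula, and the local Langlands correspondence with its character identities [WZ2, §1.1]. Theorem D removes the first hypothesis. Combined with [Ge], it also shows that for irreducible tempered $\pi$ the right side of the split formula is always $0$ or $1$.

**Corollary 7.1.** For each of the ten Wan–Zhang models, taken modulo $Z_G\cap H$, the higher Ext groups of tempered representations vanish. The geometric side of the tempered multiplicity formula equals $\operatorname{EP}(\pi)$ for every $\pi$ of finite length.

*Proof.* The vanishing is Theorem B. The equality then holds for tempered $\pi$, by [WZ1] for Models 1–9 and by Theorem D for Model 10.

We extend it as in [Pr, CF]. Both sides depend only on the character near compact elements; for $\operatorname{EP}$ this follows from Theorem C. By the Langlands classification, every character agrees there with a virtual tempered character. ∎
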